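\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rems}[theo]{Remarks}
\newtheorem{conv}[theo]{Convention}
\newtheorem*{qu}{Question}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Ab}{\mathbf A}
\newcommand{\Pb}{\mathbf P}
\newcommand{\cC}{\mathscr C}
\newcommand{\cE}{\mathscr E}
\newcommand{\cK}{\mathscr K}
\newcommand{\cN}{\mathscr N}
\newcommand{\cP}{\mathscr P}
\newcommand{\cQ}{\mathscr Q}
\newcommand{\cX}{\mathscr X}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ht}{ht}

\title[Weak approximation in degree two]{On weak approximation for del Pezzo surfaces of degree two}
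\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove weak approximation for almost all degree two del Pezzo surfaces over $\Q$ whose branch quartic has a marked rational flex, and for almost all members of a related family of cubic surfaces. For arbitrary quartics, we show that almost every locally soluble surface satisfies weak approximation away from at most 13 very large primes.
\end{abstract}

\maketitle

\section{Introduction}

A nonsingular plane quartic $F=0$ over a number field $k$ gives rise to the degree two del Pezzo surface
$$X_F\colon w^2=F(x,y,z).$$
The Galois group permutes its 56 exceptional curves through a subgroup of $W(E_7)$. A.-S.~Elsenhans and J.~Jahnel \cite{EJ} construct surfaces for many prescribed subgroups. One reason for the interest in this operation is that it determines the Brauer group, up to constants. The Brauer group may obstruct {\em weak approximation,} that is, the density of $X_F(k)$ in $\prod_v X_F(k_v)$; see \cite{KT} for examples.

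J.-L.~Colliot-Th\'el\`ene and J.-J.~Sansuc conjectured that there is no other obstruction \cite{CTS,CT}. In the typical case, the Galois group is all of $W(E_7)$ and every Brauer class is constant. The conjecture then predicts a positive answer to the following.

\begin{qu}
Does a degree two del Pezzo surface with Galois group $W(E_7)$ satisfy weak approximation?
\end{qu}

Such a surface has Picard rank one, so there is no conic bundle to work with. In degree four, the conjecture is known for surfaces with a rational point \cite{SS}. In degrees three and two, one knows weak approximation away from a finite set of places, provided there is a rational point, which in degree two is assumed sufficiently general. This is due to H.\,P.\,F.~Swinnerton-Dyer \cite{SD} and to J.~Demeio, S.~Streeter, and R.~Winter \cite{DSW}. On the statistical side, the Hasse principle holds for almost all Fano hypersurfaces \cite{BLS}, including cubic surfaces \cite{BZ}. We are not aware of any surface for which the Question has been answered.

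In this article, we consider three families of integral quartic forms. The family $\cQ$ consists of all of them, the height $\Ht(F)$ being the largest absolute value of a coefficient. The other two are
\begin{align*}
\cE_7\colon\; F&=x^3y-y^3z+b_2xy^2z+(b_6y^2+b_8xy+b_{10}x^2)z^2\\
&\qquad\qquad+(b_{12}y+b_{14}x)z^3+b_{18}z^4,\\
\cE_6\colon\; F&=x^4-y^3z+b_2x^2yz+(b_5xy+b_6x^2)z^2+(b_8y+b_9x)z^3+b_{12}z^4,
\end{align*}
for $b_i\in\Z$, with the customary height $\max|b_i|^{1/i}$ \cite{Shi,Th,Ol}. Every degree two del Pezzo surface over $\Q$ whose branch quartic has an ordinary rational flex comes from $\cE_7$. For $F\in\cE_6$, the line $z=0$ is covered by two rational exceptional curves, and contracting one of them yields a cubic surface. Densities always refer to the members of height at most $H$, for $H\to\infty$.

\begin{theo}\label{flex}
In each of the families $\cE_7$ and $\cE_6$, the forms $F$ for which $X_F$ is nonsingular and satisfies weak approximation have density one.
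\end{theo}

By birational invariance, the same holds for the cubic surfaces just mentioned.

\begin{coro}\label{moduli}
The degree two del Pezzo surfaces over $\Q$ that have Galois group $W(E_7)$ and satisfy weak approximation are Zariski dense in the moduli space.
\end{coro}

For arbitrary quartics, let $\Delta$ be the discriminant, a primitive integral polynomial of degree 27, and put
$$E(F):=\{p\text{ prime}\mid p>\Ht(F),\ p^2\mid\Delta(F)\}.$$
As $\Delta(F)\ll\Ht(F)^{27}$, this set has at most 13 elements when $F$ is nonsingular and of large height.

\begin{theo}\label{all}
All $F\in\cQ$ outside a set of density zero have the following property. If $X_F$ has points over every completion of $\Q$, then $X_F(\Q)$ is dense in
$$X_F(\R)\times\prod_{p\notin E(F)}X_F(\Q_p).$$
\end{theo}

\begin{rems}
i) Theorem \ref{all} falls short of the full conjecture for almost all quartics, exactly by the set $E(F)$. One expects $E(F)=\emptyset$ for almost all $F$. This is an instance of the conjecture on squarefree values of polynomials, which we do not prove. For $\cE_6$ and $\cE_7$, the corresponding estimate is a theorem of M.~Oller \cite{Ol}.

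ii) Counting points only gives approximation to a fixed precision at fixed places, while geometric constructions miss a set of places depending on the surface. We make the two methods meet. Theorem \ref{large} handles all primes beyond an {\em absolute} bound, including those of nodal reduction, given one rational point with non-special reduction. Proposition \ref{small} reduces density at the remaining places to finitely many open conditions, which a second moment argument then fulfils.

iii) The rational curves we start from are those of Manin, cf.\ \cite{Ma,STVA}. The idea of combining them with the group law on anticanonical curves, until the fibres become geometrically integral, comes from \cite{DSW}. The use of a second moment follows \cite{BLS}. The device of discarding points on lines of small height is used in \cite{BZ}, where it is attributed to A.~Zanoli.
\end{rems}

\begin{conv}
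Fields have characteristic $\neq2$. We write $\pi\colon X_F\to\Pb^2$ for the double cover and $\iota$ for its involution. For a finite set $S$ of places, $k_S:=\prod_{v\in S}k_v$.
\end{conv}

\section{Joining points by Bertini involutions}

Let $F$ be a quartic form over a field $K$ and $X:=X_F$. Call a line $\ell$ {\em transversal} if it meets $F=0$ in four distinct geometric points. Then $C_\ell:=\pi^{-1}(\ell)$ is a nonsingular curve of genus one, contained in the nonsingular locus of $X$.

\begin{defi}
a) The form $F$ is {\em mild} if the curve $F=0$ is geometrically nonsingular or has a node as its only singularity. Such a curve is geometrically integral, of geometric genus at least two.

b) A point $P\in X$ is {\em special} if $w(P)=0$, or if $F$ becomes even in $x$ after some linear change of coordinates taking $\pi(P)$ to $(1:0:0)$.

c) A pair $(P,Q)$ is {\em admissible} if $\pi(P)\neq\pi(Q)$ and the line $\ell$ through these points is transversal. In this case, $s_P(Q)$ is the point of $C_\ell$ linearly equivalent to $2P-Q$. The pair is {\em regular} if, moreover, $\pi(s_P(Q))$ differs from $\pi(P)$ and $\pi(Q)$.
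\end{defi}

Both conditions in c) are open, and $(P,Q)\mapsto s_P(Q)$ is a morphism. This remains true on the universal family over $\Z[\frac12]$. In characteristic zero, for $F$ mild and $P$ nonsingular, $s_P$ is a birational involution of $X$. For general $P$, it is the Bertini involution of the blow-up in $P$.

\begin{lem}\label{basic}
{\rm a)} If $(P,Q)$ is regular then so is $(P,s_P(Q))$, and $s_Ps_P(Q)=Q$.

{\rm b)} The map $P\mapsto s_P(Q)$ is \'etale wherever $(P,Q)$ is regular.

{\rm c)} Suppose that $K$ has characteristic zero, $F$ is mild, and $Q$ is a nonsingular point. Then $(P,Q)$ is regular for all $P$ in a dense open subset of $X$.
\end{lem}

\begin{proof}
Part a) is clear. For b), let $J_Q$ be the total space of the curves $C_\ell$, for $\ell$ transversal and passing through $\pi(Q)$. The map $J_Q\to X$ is an open immersion away from the points over $\pi(Q)$. On $J_Q$, the map in question is multiplication by two with origin $Q$, which is \'etale.

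For c), note that $\pi(Q)$ is not the node, so a general line through it is transversal. On each $C_\ell$, regularity excludes only finitely many $P$.
\end{proof}

For $P\in X$ and $a\in\Ab^3$ such that $\pi(P)$ and $a$ span a transversal line $\ell$, let $m(P,a)\in C_\ell$ be the point linearly equivalent to $2\,\iota P-P$. Put
$$\varphi_P(a,a'):=m(m(P,a),a').$$
This is a morphism on an open subset of $\Ab^6$. It varies algebraically with $(F,P)$, again over $\Z[\frac12]$.

If $w(P)\neq0$, we may choose coordinates such that $P=(1:0:0:1)$ and
\begin{equation}\label{normal}
F=q^2+xA_3(y,z)+A_4(y,z),\qquad q=x^2+A_2(y,z),
\end{equation}
with $A_i$ of degree $i$. Then $P$ is special exactly when $A_3=0$. On $C_\ell$, the form $w-q$ vanishes to order at least three at $P$, and its fourth zero is $m(P,a)$. Hence, for $A_3\neq0$, the points $\pi(m(P,a))$ trace out the rational curve
\begin{equation}\label{manin}
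(xA_3+A_4)/\gcd(A_3,A_4)=0.
\end{equation}

\begin{lem}\label{dominant}
Let $K$ be of characteristic zero and $F$ be mild. Then the non-special points form a dense open subset of $X$. For each of them, $\varphi_P$ is dominant.
\end{lem}

\begin{proof}
Assume $K$ algebraically closed. A common linear factor $l$ of $A_3$ and $A_4$ defines a line through $\pi(P)$ on which $F$ is a square. The plane contains only finitely many lines with this property.

Moreover, $l^2$ cannot divide both $A_3$ and $A_4$. Otherwise, $F\in(q,l)^2$, and the quartic would have two singular points or one that is not a node. Consequently, $\deg\gcd(A_3,A_4)\le1$ for all but finitely many $P$ with $w(P)\neq0$. For these $P$, one has $A_3\neq0$, and the integral curve \eqref{manin} is singular at $\pi(P)$. The first assertion follows.

Now let $P$ be non-special. The points $P_1=m(P,a)$ trace out a rational curve, which is not the ramification curve, for reasons of genus. For general $a$, the curve \eqref{manin} associated with $P_1$ is therefore singular at $\pi(P_1)$. If $\varphi_P$ were not dominant, all these curves would coincide. This would give an integral curve with infinitely many singular points.
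\end{proof}

\begin{prop}\label{irred}
Let $K$ be algebraically closed of characteristic zero and $F$ be mild. Let $\psi_i\colon V_i\to X$, for $i=1,2$, be smooth morphisms from nonsingular irreducible varieties. Then, for all $R$ in a dense open subset of $X$, the variety
$$Z_R:=\{(a,b)\in V_1\times V_2\mid(\psi_1(a),R)\text{ is regular},\ s_{\psi_1(a)}(R)=\psi_2(b)\}$$
is non-empty and irreducible.
\end{prop}

\begin{proof}
We first observe that $K(X)$ has no nontrivial finite extension unramified at all prime divisors of $X$. Indeed, the complement of the quartic has cyclic fundamental group of order four, generated by inertia \cite{Fu}. Thus the fundamental group of $X\setminus\{w=0\}$ is generated by the inertia along $w=0$, and purity of the branch locus gives the claim.

Let $L_i$ be the algebraic closure of $K(X)$ in $K(V_i)$, and $D_i\subset X$ be its branch curve. Write $\rho(P):=s_P(R)$. Let $L_1'$ be the field $L_1$, viewed as an extension of $K(X)$ via $\rho\circ\psi_1$. We choose $R$ subject to the following dense open conditions.

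i) The point $\pi(R)$ lies neither on the quartic nor on any line contained in $\pi(D_2)$, and the cover defined by $L_1$ is \'etale over $R$ and $\iota R$.

ii) For one fixed nonsingular point $P'$ of $X$ on each component of $D_1$, the pair $(P',R)$ is admissible and $s_{P'}(R)\notin D_2$. This can be arranged since $s_{P'}$ is birational.

The surface $J_R$ is open in the blow-up of $X$ in $R$ and $\iota R$, and $\rho$ is finite \'etale on it. By i), $L_1$ is unramified along the two exceptional curves. Hence a prime divisor that ramifies in $L_1'$ either lies over a line through $\pi(R)$ or is the image under $\rho$ of a component of $D_1$. By i) and ii), it is not contained in $D_2$.

The intersection of the Galois closures of $L_1'$ and $L_2$ is therefore unramified, and so equals $K(X)$. Thus $L_1'\otimes_{K(X)}L_2$ is a field. As the extensions $K(V_i)/L_i$ are regular, $K(V_1)\otimes_{K(X)}K(V_2)$ is a domain, the first factor being taken via $\rho\circ\psi_1$. Finally, by Lemma \ref{basic}, $Z_R$ is the fibre product of two smooth dominant morphisms to $X$. All its components dominate $X$, and we have just shown that there is exactly one.
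\end{proof}

\begin{coro}\label{finite}
There is an absolute constant $p_0\ge3$ with the following property. Let $\kappa$ be a finite field of characteristic $>p_0$, $F$ be mild over $\kappa$, $P\in X(\kappa)$ be non-special, and $Q,R\in X(\kappa)$ be nonsingular.

Then there are $a_1,a_2,a_3\in\kappa^6$ in the domain of $\varphi:=\varphi_P$ such that $\varphi$ is smooth at $a_1$ and
$$s_{\varphi(a_2)}s_{\varphi(a_3)}(R)=s_{\varphi(a_1)}(Q),$$
all three pairs involved being regular.
\end{coro}

\begin{proof}
All conditions are constructible, so the assertion for a given field is a first order sentence in the language of rings. If it failed for finite fields of arbitrarily large characteristic, it would fail in an ultraproduct $K$ of characteristic zero. Over such a field, every geometrically irreducible variety has a rational point \cite{Ax}. It thus suffices to prove the assertion over $K$.

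By Lemma \ref{dominant}, $\varphi$ is smooth on a dense open subset $V\subset\Ab^6$. Apply Proposition \ref{irred} over $\overline K$ to $\psi_1=\varphi|_V$ and to $\psi_2(a)=s_{\varphi(a)}(Q)$. By Lemma \ref{basic}, the latter is smooth on the dense open subset of $V$ where the pair is regular.

The map $a\mapsto s_{\varphi(a)}(R)$ is dominant, too. So there is $a_3\in V(K)$ such that $(\varphi(a_3),R)$ is regular and $R':=s_{\varphi(a_3)}(R)$ lies in the open set given by the proposition. Take a $K$-point $(a_2,a_1)$ of $Z_{R'}$.
\end{proof}

\section{Propagation of rational points}

We start with the large places. The result applies to individual surfaces, over any number field.

\begin{theo}\label{large}
Let $k$ be a number field and $F$ be a nonsingular quartic form over $\mathscr O_k$. Let $v$ be a place of residue characteristic $>p_0$ with $v(\Delta(F))\le1$. Suppose that some $P\in X_F(k)$ has non-special reduction at $v$.

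Let $S$ be a finite set of places not containing $v$, and $Z$ be the closure of $X_F(k)$ in $X_F(k_S)$. Then the closure of $X_F(k)$ in $X_F(k_S)\times X_F(k_v)$ is $Z\times X_F(k_v)$.
\end{theo}

\begin{proof}
By \cite{PS}, a discriminant of valuation one means that the quartic over $\mathscr O_v$ is regular and its special fibre has a single node. In that case, $F$ has valuation exactly one at every primitive vector reducing to the node, and so is not a square there. Hence the reduction of $F$ is mild and every $k_v$-point of $X_F$ has nonsingular reduction.

The normal form \eqref{normal} can be achieved over $\mathscr O_v$. Thus $P$ is non-special over $k$, and $\varphi:=\varphi_P$ is dominant. Given $Q\in X_F(k)$ and $R\in X_F(k_v)$, we have to approximate $Q$ at $S$ and $R$ at $v$. Consider
$$\Psi(a_1,\dots,a_4):=s_{\varphi(a_4)}s_{\varphi(a_3)}s_{\varphi(a_2)}s_{\varphi(a_1)}(Q),$$
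a $k$-morphism on the open subset of $\Ab^{24}$ where all four pairs are regular. By Lemma \ref{basic}, $\Psi(a,a,a,a)=Q$ for general $a\in k^6$.

Choose $a_4\in k_v^6$ such that $(\varphi(a_4),R)$ is regular, and put $R':=s_{\varphi(a_4)}(R)$. Apply Corollary \ref{finite} to the reductions of $P$, $Q$, and $R'$, and lift $a_2,a_3$ arbitrarily to $\mathscr O_v^6$. The map $a\mapsto s_{\varphi(a)}(Q)$ is smooth at the reduced point $a_1$. By Hensel's lemma, $a_1$ has a lift satisfying
$$s_{\varphi(a_1)}(Q)=s_{\varphi(a_2)}s_{\varphi(a_3)}(R').$$
Then $\Psi(a_1,\dots,a_4)=R$. Weak approximation on $\Ab^{24}$ completes the proof.
\end{proof}

Now let $S$ be a finite set of places of $\Q$. Denote by $\cX(\Q_S)$ the space of pairs $(F,P)$, where $F$ is a quartic form over $\Q_S$, nonsingular at each place, and $P\in X_F(\Q_S)$. Its projection to the space of such forms is open and proper.

\begin{prop}\label{small}
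Let $F_0$ be such a form, with $X_{F_0}(\Q_S)\neq\emptyset$. Then there are a neighbourhood $\cN$ of $F_0$ and open sets $\Omega_0,\dots,\Omega_r\subset\cX(\Q_S)$, each meeting $X_F(\Q_S)$ for all $F\in\cN$, with the following property.

Let $X$ be a degree two del Pezzo surface over $\Q$ that is identified over $\Q_S$, by rescaling the coordinates, with $X_F$ for some $F\in\cN$. If $X(\Q)$ meets every $\Omega_i$, then it is dense in $X(\Q_S)$.
\end{prop}

\begin{proof}
Let $Z$ be the closure of $X(\Q)$. By continuity, $Z$ contains the image of the $\Q_S$-points under $\varphi_P$, for every $P\in X(\Q)$. It also contains $s_R(Q)$ whenever $R\in Z$, $Q\in X(\Q)$, and $(R,Q)$ is regular at each place.

By Lemma \ref{dominant}, there are $P_0\in X_{F_0}(\Q_S)$ and $a_0\in\Q_S^6$ such that $\varphi_{P_0}$ is smooth at $a_0$. So $(F,P,a)\mapsto(F,P,\varphi_P(a))$ is a submersion at $(F_0,P_0,a_0)$. Hence there are open sets $\Omega_0\ni(F_0,P_0)$ and $U\ni(F_0,\varphi_{P_0}(a_0))$ such that, for $(F,P)\in\Omega_0$, the image of $\varphi_P$ contains the fibre $U_F$. If $X(\Q)$ meets $\Omega_0$, we thus have $U_F\subset Z$.

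Let $T\in X_{F_0}(\Q_S)$ be arbitrary. Choose $R_0\in U_{F_0}$ such that $(R_0,T)$ is regular at each place, and put $Q_0:=s_{R_0}(T)$. By Lemma \ref{basic}, the map
$$(F,R,Q)\mapsto(F,s_R(Q),Q)$$
is a local isomorphism at $(F_0,R_0,Q_0)$. This gives open sets $\Omega_T\ni(F_0,Q_0)$ and $U_T\ni(F_0,T)$ such that, for $(F,Q)\in\Omega_T$, every point of $U_T$ over $F$ is of the form $s_R(Q)$ with $R\in U_F$. If $X(\Q)$ meets $\Omega_0$ and $\Omega_T$, then $Z$ contains all points of $U_T$ over $F$.

Finitely many of the sets $U_T$ cover $X_{F_0}(\Q_S)$. By properness, they cover $X_F(\Q_S)$ for all $F$ near $F_0$. Take the corresponding sets $\Omega_T$ as $\Omega_1,\dots,\Omega_r$.
\end{proof}

\section{Rational points in prescribed open sets}

Fix one of the three families, and let $n$ be its number of coefficients. For $M\ge2$, put
$$S=S_M:=\{\infty\}\cup\{p\le M\},\qquad\cK_M:=[-1,1]^n\times\prod_{p\le M}\Z_p^n.$$
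For $F$ of height at most $H$ and $P=(x,y,z)$, we define rescaled versions $F^*$ and $P^*$, as well as a number $Y$, as follows.

For $\cQ$, put $T:=H^{2/3}$, $F^*:=F/H$, $P^*:=P/T$, and $Y:=H^{11/6}$. For $\cE_7$ and $\cE_6$, let $(\alpha,\beta,\gamma)$ be $(4,6,18)$ and $(3,4,12)$, respectively. Here $F^*$ has the coefficients $b_i/H^i$, while $P^*:=(x/H^\alpha,y/H^\beta,z)$ and $Y:=H^{\gamma/2}$. In all cases,
$$F(P)=Y^2F^*(P^*).$$

We map $F$ to $j_H(F):=(F^*,F,\dots,F)\in\cK_M$ and identify $X_F(\Q_S)$ with $X_{j_H(F)}(\Q_S)$. A {\em cell} in $\cK_M$ is the product of a real cube and a residue class modulo $N=\prod_{p\le M}p^r$, for some $r\ge1$. The points $j_H(F)$ equidistribute among cells.

Write rational points as $(P,w)$ with $P\in\Z^3$ primitive. Two of them, $(P,w)$ and $(P',w')$, form an {\em $M_1$-coprime pair} if no prime $>M_1$ divides both $w$ and $w'$.

\begin{prop}\label{count}
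Let $F_0\in\cK_M$ be nonsingular at each place, and let $\Omega\subset\cX(\Q_S)$ be an open set meeting $X_{F_0}(\Q_S)$. Then $F_0$ has a neighbourhood, every cell in which has the following properties. Proportions are taken among the $F$ with $j_H(F)$ in the cell.

{\rm a)} The proportion of $F$ with $X_F(\Q)\cap\Omega=\emptyset$ is at most $4/M+o(1)$.

{\rm b)} For the family $\cQ$ and every $\varepsilon>0$, there is $M_1$ such that the proportion of $F$ without an $M_1$-coprime pair is at most $4/M+\varepsilon+o(1)$.
\end{prop}

\begin{proof}
Implied constants may depend on the cell and on the choices in Step 1.

\smallskip\noindent
{\em Step 1. The points to be counted.}
Choose a point $(P_v,w_v)_{v\in S}$ of $\Omega$ over $F_0$, with $w$ and $z$ nonzero at every place. Normalise $P_p\in\Z_p^3$ to be primitive. For $\cE_6$ and $\cE_7$, rescale further so that all $P_v$ have the same last coordinate $z_0$, a positive integer composed of primes $\le M$. In these two cases, put $d:=z_0^3$ and let $L$ be the lattice spanned by $xz^3,yz^3,z^4$. For $\cQ$, put $d:=1$ and let $L$ be the lattice of all integral quartic forms.

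Let $I$ be a small box around $P_\infty$. For $\cE_6$ and $\cE_7$, it is taken within the plane $z=z_0$. We take $I$ and the neighbourhood of $F_0$ so small that $F^*(P^*)\asymp1$ for $P^*\in I$, that $N$ is highly divisible, and that all points constructed below lie in $\Omega$.

Fix the coefficients not belonging to $L$. All estimates will be uniform in them. Then $F$ runs through the members of a coset $F_1+NL$ for which $F^*$ lies in a cube $B$. We write $\Ex$ for the average over these $F$.

Choose $P_1\in\Z^3$ congruent to each $P_p$ modulo $dN$, with last coordinate $z_0$ in the cases $\cE_6$ and $\cE_7$. By Hensel's lemma, there is an integer $w_1$, close to each $w_p$, such that $w_1^2\equiv F_1(P_1)\pmod{dN}$. Put
$$e:=\prod_{p\le M}p^{v_p(2w_p)},\qquad W:=dN/e.$$
For $w=w_1+Wu$, we have
\begin{equation}\label{perm}
\frac{w^2-w_1^2}{dN}=\frac{2w_1}{e}\,u+\frac We\,u^2.
\end{equation}
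For every $p\le M$, the linear coefficient is a $p$-adic unit and the quadratic one is divisible by $p$. So this polynomial permutes the residues modulo each power of $p$.

Let $\cP$ be the set of primitive $P\equiv P_1\pmod{dN}$ with $P^*\in I$. For $\cQ$, we discard those $P$ that are orthogonal to a nonzero integral vector of length $<T^{2/5}$. Their number is
$$\ll\sum_{0<|u|<T^{2/5}}T^2/|u|\ll T^{14/5}.$$
For the remaining ones, the lattice $P^\perp$, whose determinant is $\asymp T$, has a basis of length $O(T^{3/5})$. We have $\#\cP\asymp T^3=H^2$ for $\cQ$, and $\#\cP\asymp H^{\alpha+\beta}=HY$ otherwise. In all cases, $Y=o(\#\cP)$.

For $P\in\cP$, put $\nu_P(F):=2|w|/e$ if $F(P)=w^2$ for an integer $w\equiv w_1\pmod W$ of the same sign as $w_\infty$. Otherwise, put $\nu_P(F):=0$. When $\nu_P(F)\neq0$, the rational point $(P,w)$ lies in $\Omega$.

\smallskip\noindent
{\em Step 2. Geometry of numbers.}
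Let $P\neq P'$ be in $\cP$. Let $\delta$ be the greatest common divisor of the entries of $P\times P'$, and put $\theta:=|P^*\times P'^*|>0$. The forms $F^*$, for $F\in F_1+NL$, form an affine lattice $\Lambda$, of covolume $c$, say. On the real affine space it spans, consider
$$\ev(F^*):=(F^*(P^*),F^*(P'^*))\in\R^2.$$
We need three facts, each uniform in $P$ and $P'$.

i) {\em The affine lattice $\ev(\Lambda)$ has covolume $c':=(dN)^2\delta/Y^4$.} Indeed, $G\mapsto G(P)/d$ maps $L$ onto $\Z$, and likewise for $P'$. The two functionals are proportional modulo a prime power exactly when $P$ and $P'$ are. Their joint image is thus
\begin{equation}\label{image}
\{(t,t')\in\Z^2\mid t'\equiv\mu t\pmod\delta\}
\end{equation}
for some unit $\mu$ modulo $\delta$.

ii) {\em The kernel of the linear part of $\ev$ is spanned over $\R$ by lattice vectors of length $o(1)$.} For $\cQ$, take the products $Nll'g$, where $l$ and $l'$ run through the short bases of $P^\perp$ and $P'^\perp$, and $g$ is a quadratic monomial. They span the quartics vanishing at both points, and their rescaled length is $O(T^{6/5}/H)=O(H^{-1/5})$. In the other cases, take $Nz^3$ times the linear form with coefficient vector $P\times P'$. Its rescaled length is $O(H^{\alpha+\beta-\gamma})$.

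iii) {\em The linear part of $\ev$ has a right inverse of norm $O(1/\theta)$, and $\delta/(\theta Y)=o(1)$.} For the first claim, multiply linear forms vanishing at $P^*$ or $P'^*$ by $z^3$, which is bounded away from zero on $I$. For the second, note that $\theta\ge\delta/T^2$ for $\cQ$, and $\theta\ge\delta/H^\beta$ otherwise.

\smallskip\noindent
{\em Step 3. The moments.}
Let $\tau_M(\delta)$ count the divisors of $\delta$ that have no prime factor $\le M$. We claim that, uniformly,
\begin{equation}\label{moments}
\Ex\,\nu_P=1+o(1),\qquad\Ex\,\nu_P^2\ll Y,\qquad\Ex\,\nu_P\nu_{P'}\le(1+o(1))\,\tau_M(\delta).
\end{equation}

Let $g_t$ be the density of the image under $\ev$ of Lebesgue measure on the $t$-neighbourhood of $B$. By ii), the kernel lattice has a fundamental domain of diameter $o(1)$. Attaching it to each lattice point shows that, for some $t=o(1)$,
\begin{equation}\label{fibre}
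\#\{F^*\in\Lambda\cap B\mid\ev(F^*)=\xi\}\le(c'/c)\,g_t(\xi).
\end{equation}
We apply this for $\xi=(w^2/Y^2,w'^2/Y^2)$, where $w=w_1+Wu$ and $w'=w_1+Wu'$.

By \eqref{perm} and \eqref{image}, the condition $\xi\in\ev(\Lambda)$ is a congruence on $(u,u')$ modulo $\delta$. Let $p^j$ exactly divide $\delta$. If $p\le M$, there are $p^j$ solutions modulo $p^j$, by the permutation property. If $p>M$, write $P'\equiv\lambda P\pmod{p^j}$. The congruence then reads
$$(w'-\lambda^2w)(w'+\lambda^2w)\equiv0\pmod{p^j},$$
and has at most $(j+1)p^j$ solutions. Altogether, there are at most $\delta\,\tau_M(\delta)$ classes modulo $\delta$.

Within one class, $(w,w')$ runs through a grid of mesh $W\delta$. Moving it within a square of the grid changes $\xi$ by $O(\delta/Y)$. By iii), $g_t(\xi)$ is at most the value of $g_{t'}$ at the moved point, for some $t'=o(1)$. Also, $|ww'|\asymp Y^2$ changes by a factor $1+o(1)$. Hence the class contributes to $\sum_F\nu_P\nu_{P'}$ at most
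$$(1+o(1))\,\frac{c'}{c\,(W\delta)^2}\int_0^\infty\!\!\int_0^\infty\frac{4ww'}{e^2}\,g_{t'}\Big(\frac{w^2}{Y^2},\frac{w'^2}{Y^2}\Big)\,dw\,dw'=(1+o(1))\,\frac{\vol B}{c\,\delta}.$$
Here we used $eW=dN$. The number of forms is $(1+o(1))\vol B/c$, so the third estimate follows.

For the first estimate, use evaluation at $P$ alone. The image now has covolume $dN/Y^2$, every $w\equiv w_1\pmod W$ gives a point of it, and there is a bounded right inverse. The kernel is spanned by short vectors, namely linear forms vanishing at $P$ times cubic monomials (only $z^3$ for $\cE_6$ and $\cE_7$). The same computation gives the upper bound. Shrinking $B$ instead of enlarging it gives the matching lower bound. The second estimate follows from the first, since $\nu_P\ll Y$.

\smallskip\noindent
{\em Step 4. The distribution of $\delta$.}
Let $\sigma(q)$ be the number of pairs $P\neq P'$ with $q\mid\delta$, divided by $(\#\cP)^2$. For fixed $D\ge1$, we claim that
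\begin{equation}\label{tail}
\sum_{q>D}\sigma(q)\ll1/D+o(1).
\end{equation}
For $\cQ$, fix $P$. Then $P\times P'=qu$ for a nonzero $u\in P^\perp$ of length $O(T^2/q)$. There are $O(T^3/q^2+T^2/q)$ such vectors, and each comes from $O(1)$ points $P'$. Summing over $D<q\ll T^2$ gives \eqref{tail}. In the other cases, $q$ divides $z_0(x-x')$ and $z_0(y-y')$. So $q\ll H^\beta$, and there are $O((H^\alpha/q+1)H^\beta/q)$ points $P'$, which again suffices.

Let $q$ be fixed and without prime factors $\le M$. Then $\cP$ equidistributes in $\Pb^2(\Z/q\Z)$ for $\cQ$, and in the affine plane over $\Z/q\Z$ otherwise. Hence $\sigma(q)\le q^{-2}+o(1)$. Together with \eqref{tail}, this bounds the average of $\tau_M(\delta)$ by
$$1+\sum_{q>M}q^{-2}+o(1)\le1+1/M+o(1).$$

\smallskip\noindent
{\em Step 5. Proof of {\rm a)}.}
Put $\nu:=(\#\cP)^{-1}\sum_P\nu_P$. By \eqref{moments}, Step 4, and $Y=o(\#\cP)$, it has mean $1+o(1)$ and variance at most $1/M+o(1)$. By Chebyshev's inequality, $\nu>\frac12$ outside a proportion $4/M+o(1)$.

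\smallskip\noindent
{\em Step 6. Proof of {\rm b)}.}
Let $\nu'$ be the part of $\nu^2=(\#\cP)^{-2}\sum\nu_P\nu_{P'}$ coming from pairs that are not $M_1$-coprime. The diagonal contributes $o(1)$ to $\Ex\,\nu'$. We split the other terms, using a parameter $D$.

By \eqref{moments} and \eqref{tail}, the pairs with $\delta>D$ contribute
$$\ll\sum_{q>\sqrt D}\sigma(q)+\sqrt D\sum_{q>D}\sigma(q)\ll D^{-1/2}+o(1).$$
The pairs with $\delta\le D$ and $\theta<D^{-2}$ make up a proportion $O(D^{-4})+o(1)$, and so contribute $O(D^{-3})+o(1)$.

For the remaining pairs, $g_t\ll\theta^{-2}\le D^4$ by iii). By \eqref{fibre}, each $(w,w')$ then contributes $O(D^5/Y^2)$ to $\Ex\,\nu_P\nu_{P'}$. There are only $O(\sum_{p>M_1}Y^2/p^2)=O(Y^2/M_1)$ pairs $(w,w')$ with a common prime factor $>M_1$. Therefore,
$$\Ex\,\nu'\ll D^{-1/2}+D^5/M_1+o(1).$$
Choose first $D$ and then $M_1$ large. Then $\nu'<\frac14$ outside a proportion $\varepsilon+o(1)$. If also $\nu>\frac12$, then $\nu^2>\nu'$, and an $M_1$-coprime pair exists.
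\end{proof}

Call a member $F$ {\em locally soluble} if it is nonsingular and $X_F$ has points over every completion of $\Q$. The singular members have density zero.

\begin{coro}\label{fixed}
{\rm a)} For every $M$, the locally soluble $F$ for which $X_F(\Q)$ is not dense in $X_F(\Q_{S_M})$ have density zero.

{\rm b)} In $\cQ$, the upper density of the locally soluble $F$ without an $M_1$-coprime pair tends to zero as $M_1\to\infty$.
\end{coro}

\begin{proof}
For $\eta>0$, let $\cK_M(\eta)\subset\cK_M$ consist of the forms that, at each $v\in S_M$, satisfy $|\Delta|_v\ge\eta$ and define a surface with a $\Q_v$-point. This set is compact. For fixed $M$, the limiting proportion of locally soluble $F$ with $j_H(F)\notin\cK_M(\eta)$ tends to zero with $\eta$.

a) Cover $\cK_M(\eta)$ by finitely many compact neighbourhoods as in Proposition \ref{small}. It is then enough to show the following. Let $\cC\subset\cK_M$ be a compact set of nonsingular forms, and $\Omega$ be an open set meeting the fibre over each point of $\cC$. Then the locally soluble $F$ with $j_H(F)\in\cC$ and $X_F(\Q)\cap\Omega=\emptyset$ form a proportion $o(1)$.

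Take $M'>M$. Let $\cC'\subset\cK_{M'}(\eta')$ be the preimage of $\cC$, and $\Omega'\subset\cX(\Q_{S_{M'}})$ that of $\Omega$. For small $\eta'$, passing to $\cC'$ loses a proportion of at most $1/M'+o(1)$. Partition $\cK_{M'}$ into cells. By compactness, if the partition is fine enough, then Proposition \ref{count} applies, with $\Omega'$, to every cell meeting $\cC'$. The proportion in question is thus at most $5/M'+o(1)$. Now let $M'\to\infty$.

b) Argue in the same way, with $\cC'=\cK_{M'}(\eta')$ and $\Omega'$ the whole space. Use Proposition \ref{count}.b) with $\varepsilon=1/M'$. Only finitely many cells occur, so one value of $M_1$ serves for all of them. The upper density is then at most $6/M'$.
\end{proof}

\section{Application to quartics with a rational flex}

The quartics in $\cE_7$ and $\cE_6$ are nonsingular along $z=0$. Hence $\Delta(F)$ has the same zeroes as the irreducible discriminant of the corresponding root system, cf.\ \cite{Th,Ol}. Its weight in the $b_i$ is $27\gamma-36(\alpha+\beta)$, which is $126$ and $72$, respectively. This is the number of roots, so the two discriminants agree up to a constant factor.

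We use the following case of Oller's tail estimate \cite[Theorem 1.2]{Ol}, obtained by taking his parameter $M$ to be the height bound.

\begin{theo}[Oller]\label{oller}
In $\cE_6$ and $\cE_7$, the members of height at most $H$ whose discriminant is divisible by the square of a prime $>H$ form a proportion $o(1)$.
\end{theo}

\begin{lem}\label{point}
For $F$ in $\cE_7$ or $\cE_6$, the point $(1:1:0:1)\in X_F(\Q)$ has non-special reduction at every prime $p>3$.
\end{lem}

\begin{proof}
Substitute $y\mapsto y+x$ and write $F=x^4+x^3B_1+x^2B_2+xB_3+B_4$. The substitution $x\mapsto x-B_1/4$ yields \eqref{normal}, with
$$A_3=B_3-\tfrac12B_1B_2+\tfrac18B_1^3.$$
For $\cE_7$, we have $B_1\equiv y$ and $B_2\equiv B_3\equiv0$ modulo $z$. So $A_3\equiv y^3/8\pmod z$. For $\cE_6$, both $B_1$ and $B_2$ are divisible by $z$, and $A_3\equiv B_3\equiv-3y^2z\pmod{z^2}$. In either case, $A_3$ is nonzero modulo $p$.
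\end{proof}

\begin{proof}[Proof of Theorem \ref{flex}]
Let $\varepsilon>0$. By Theorem \ref{oller} and Lemma \ref{sieve}, there is $M>p_0$ such that, outside a set of upper density $\varepsilon$, no prime $p>M$ satisfies $p^2\mid\Delta(F)$.

Every nonsingular member is locally soluble, since it has a rational point. By Corollary \ref{fixed}.a), $X_F(\Q)$ is dense in $X_F(\Q_{S_M})$ outside a further set of density zero. By Lemma \ref{point}, Theorem \ref{large} applies at every prime $p>M$. Adding one prime at a time, we obtain density at every finite set of places. As $\varepsilon$ was arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{moduli}]
The generic member of $\cE_7$ has Galois group $W(E_7)$, cf.\ \cite{Shi}. The members with a smaller group form a thin set. A thin set omits a fixed positive proportion of the residue classes modulo infinitely many primes \cite[Chapter 13]{Se}, and so has density zero.

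The members with full group that satisfy weak approximation therefore have density one. In particular, they are Zariski dense in $\Ab^7$. This space dominates the moduli space, since a general quartic has an ordinary flex.
\end{proof}

\section{Another application: Arbitrary quartics}

Here, no rational point is given in advance. Moreover, a point $(P,w)$ found by counting has special reduction at the primes dividing $w$. This is the reason for constructing coprime pairs.

\begin{proof}[Proof of Theorem \ref{all}]
Let $\mathscr Y\subset\Ab^{15}_\Z$ be the closure of the $\mathrm{GL}_3$-translates of the forms that are even in $x$. These forms make up a linear space of dimension nine, stable under $\mathrm{GL}_1\times\mathrm{GL}_2$. Hence $\dim\mathscr Y_\Q\le9+9-5=13$.

By Ekedahl's sieve for subschemes of codimension at least two \cite{Ek}, the upper density of the $F$ whose reduction modulo some prime $p>M$ lies in $\mathscr Y$ tends to zero as $M\to\infty$.

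Let $\varepsilon>0$. We combine this with Corollary \ref{fixed}.b) and Lemma \ref{sieve}. There is $M>p_0$ such that the locally soluble $F$ of height at most $H$, except for a proportion $\varepsilon+o(1)$ of all forms, satisfy the following.

i) For no prime $p>M$ does the reduction of $F$ lie in $\mathscr Y$.

ii) The surface $X_F$ has an $M$-coprime pair of rational points.

iii) No prime $M<p\le H$ satisfies $p^2\mid\Delta(F)$.

By Corollary \ref{fixed}.a), we may also assume that $X_F(\Q)$ is dense in $X_F(\Q_{S_M})$.

Let $p>M$ be a prime not in $E(F)$. By iii) and the definition of $E(F)$, we have $v_p(\Delta(F))\le1$. By ii), one of the two points has $w\not\equiv0\pmod p$. By i), its reduction is non-special. So Theorem \ref{large} applies at $p$. Adding such primes one at a time shows that $X_F(\Q)$ is dense in the product over all places outside $E(F)$. Finally, let $\varepsilon\to0$.
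\end{proof}

\appendix
\section{An elementary sieve estimate}

\begin{lem}\label{sieve}
In each of the three families, the members of height at most $H$ such that $p^2\mid\Delta(F)$ for some prime $M<p\le H$ form a proportion $O(1/M+1/\log H)$.
\end{lem}

\begin{proof}
On each family, $\Delta$ is an irreducible polynomial over $\Q$. It therefore has $O(p^{n-1})$ zeroes modulo $p$, and the gradient vanishes at $O(p^{n-2})$ of them. Every coefficient runs through an interval of length at least $H\ge p$. So the classes with vanishing gradient account for a proportion $O(1/p^2)$, and the other zeroes for $O(1/p)$.

Within a class of the second kind, the condition $p^2\mid\Delta$ determines one coefficient modulo $p^2$, once the others are given. It thus holds for a fraction $O(1/p+p/H)$ of the class. Altogether, the prime $p$ contributes $O(1/p^2+1/H)$. Summing over $M<p\le H$ gives the assertion.
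\end{proof}

\end{document}
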